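\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\co}{\colon}
\newcommand{\RG}{R\Gamma}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\AT}{\mathrm{AT}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
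\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title[The Artin-Tate pairing over the integers]{Syntomic Steenrod operations \\ and the Artin-Tate pairing over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng and Carmeli-Feng proved that the Artin-Tate pairing on the higher Brauer group of a smooth projective variety of even dimension over a finite field is alternating. We prove this for every projective local complete intersection of even dimension over $\Z$, with no condition on the reduction at $2$ or on the real points. The main ingredient is a suspension theorem for operations on logarithmic differential forms in characteristic $2$. It allows us to extend the relevant Steenrod square to an operation on syntomic cohomology over $\Z$ which is stable under $\PP^1$-suspension.
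\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Tate conjectured in \cite{Tat} that the Artin-Tate pairing on the Brauer group of a surface over a finite field is alternating. The pairing is easily seen to be skew-symmetric, so the question concerns the $2$-primary part. Feng \cite{Fen} settled it in odd characteristic. His theorem covers all smooth projective varieties $X$ of dimension $2d$, with Jahn's higher Brauer group \cite{Jah}
\[
\Br^d(X)_{\nd}[2^\infty] = H^{2d+1}(X;\Z_2(d))_{\tors}
\]
in place of the Brauer group. Carmeli and Feng \cite{CF} proved the corresponding theorem in characteristic $2$, where $\Z_2(d)$ is the syntomic complex.

The same group and the same pairing exist for a projective scheme over $\Z$ of absolute dimension $2d$. Here one should take cohomology on the Artin-Verdier compactification $\ol{X}$, as Flach and Morin do in their conjecture on the special values of $\zeta(X,s)$ \cite{FM}. The weight $d$ corresponds to the central point. It is natural to ask whether Tate's conjecture holds in this generality. Alternation is not a formal matter: it fails for the Cassels-Tate pairing of some Jacobians \cite{PS}, and for the linking form of some $5$-manifolds.

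Two difficulties appear over $\Z$. The prime $2$ is neither invertible nor zero, so that neither the \'etale Steenrod operations of \cite{Fen} nor the syntomic ones of \cite{CF} apply. Moreover, the real points contribute $2$-torsion.

\subsection{Results}

Let $X$ be projective over $\Z$ and of pure Krull dimension $2d \geq 2$. For a prime $p$, we put
\[
\Br^d(\ol{X})_{\nd}[p^\infty] := H^{2d+1}(\ol{X};\Z_p(d))_{\tors}.
\]
The right side is syntomic cohomology, modified along $X(\R)$ as in \cite{FM}. We recall it in \S\ref{sec: pairings}, where we also define the Artin-Tate pairing $\langle\cdot,\cdot\rangle_{\AT}$. For smooth varieties over finite fields these are the groups and pairings of \cite{Fen} and \cite{CF}.

\begin{thm}\label{thm: main}
Let $X$ be a projective local complete intersection scheme over $\Z$, of pure dimension $2d$. For every prime $p$, the pairing $\langle\cdot,\cdot\rangle_{\AT}$ on $\Br^d(\ol{X})_{\nd}[p^\infty]$ is alternating.
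\end{thm}

The scheme $X$ need not be flat over $\Z$. So the theorem applies to every regular projective scheme of even dimension, and it contains the main theorem of \cite{Fen}. It also applies to singular local complete intersections, over $\Z$ or over a finite field. Combining it with Sato's duality theorem gives the following.

\begin{cor}\label{cor: square}
Let $X$ be regular of pure dimension $2d$, and flat and projective over the ring of integers of a number field. Suppose that $X$ has good or semistable reduction at the primes above $p$. Then $\Br^d(\ol{X})_{\nd}[p^\infty]$ is finite and $\langle\cdot,\cdot\rangle_{\AT}$ is a non-degenerate alternating pairing on it. In particular its order is a square, including when $p=2$.
\end{cor}

\begin{remark}
We do not treat proper schemes which are not projective, nor singularities worse than local complete intersections. In particular we do not recover the non-projective varieties allowed in \cite{CF}.
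\end{remark}

\subsection{Overview of the proof}

\subsubsection*{Step 1: Reduction to a Steenrod square}
As in \cite{Fen}, we have $\langle y,y\rangle_{\AT} = \frac12\int_X \Sq^{2d}(\ol{y})$. Here $\Sq^{2d}$ is the operation from weight $d$ to weight $2d$ defined by the $E_\infty$-structure on cochains. This is explained in \S\ref{sec: pairings}.

\subsubsection*{Step 2: A suspension theorem in characteristic $2$}
In \S\ref{sec: forms} we show that the $\PP^1$-suspension map from $\Omega^w_{\log}$ to $\Omega^{w+1}_{\log}$ induces an isomorphism on Ext groups into $\Omega^m$ for $m\leq 2w$. The case $m=0$ comes from Mac Lane cohomology, and the general case is reduced to a calculation with target $\cO$ by passing to tangent bundles.

\subsubsection*{Step 3: Stabilization over $\Z$}
Over $\Q$, Voevodsky's operation extends $\Sq^{2d}$ to all weights. The obstruction to spreading this extension over $\Z$ lies in groups which vanish by Step 2. This gives the following theorem, proved in \S\ref{sec: stable}.

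\begin{thm}\label{thm: stable}
For local complete intersection schemes $X$ of finite type over $\Z$, and $w\geq d\geq 1$, there are natural additive maps
\[
\Phi\co H^{a}(\ol{X};\F_2(w))\rightarrow H^{a+2d}(\ol{X};\F_2(w+d))
\]
which equal $\Sq^{2d}$ when $w=d$, and satisfy $\Phi(yh)=\Phi(y)h$ on $X\times\PP^1$, where $h=c_1(\cO(1))$.
\end{thm}

\subsubsection*{Step 4: A vanishing theorem of Wu type}
In \S\ref{sec: alternating} we show that $\int_X\phi(\ol{y})=0$ for every torsion class $y$ and \emph{every} stable operation $\phi$. We embed $X$ in a product of Grassmannians, whose cohomology has no torsion in the relevant degree, and deform to the normal bundle. No Cartan formula, Adem relation or duality theorem is needed.

\subsection{Comparison with earlier arguments}

Step 1 is due to Feng. Carmeli-Feng, following Lurie and Mathew, and independently Annala-Elmanto \cite{AE}, transport Voevodsky's operations to characteristic $p$ through an infinitely ramified base. We also start from Voevodsky's operations, but we must stay over $\Z$, and this is the reason for Step 2. The comparison of two kinds of Steenrod square in characteristic $0$ (Lemma \ref{lem: char 0}) is a form of a result of Bachmann-Hopkins that is also used in \cite{CF}.

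Step 2 is an analogue of the $\PP^1$-Freudenthal theorem of \cite{ABH}, for a cohomology theory which is not $\A^1$-invariant. Very recently Bachmann and Hopkins \cite{BH} determined the operations on motivic cohomology at the characteristic, and the dual motivic Steenrod algebra over any base. Their work may well give another proof of Theorem \ref{thm: stable}. We do not use it.

Wu formulas were proved by means of projective embeddings by Benoist \cite{Ben} and, over rings of $S$-integers in which $2$ is invertible, by Carmeli-Shusterman-Zehavi \cite{CSZ}. Step 4 follows this strategy. In it we construct by hand the little that we need of the Gysin map, for which Tang \cite{Tan} has a general theory.

\section{Pairings for schemes over the integers}\label{sec: pairings}

From now on, schemes are separated, of finite type and local complete intersections over $\Z$, unless another base is specified. We write $\Lambda$ for $\Z_p$ or $\Z/p^r$.

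\subsection{Cohomology of the Artin-Verdier compactification}

We use the following properties of the syntomic cohomology $\RG_{\syn}(X;\Lambda(w))$ of Bhatt-Lurie; see \cite[\S 8, \S 9]{BL} and \cite[\S 1]{BM}.

\begin{enumerate}
\item[(S1)] It is an \'etale sheaf of graded $E_\infty$-algebras, in degrees $\geq 0$. If $p$ is invertible, it is the cohomology of the usual Tate twist. For $w<0$ it is the cohomology of the extension by zero of this twist from $X[1/p]$. The complex $\Z_p(1)$ is the completion of $\G_m[-1]$. On regular $\F_p$-schemes $\F_p(w)=\Omega^w_{\log}[-w]$, compatibly with symbols.
\item[(S2)] It satisfies the projective bundle formula, and it takes the blow-up square of a regular immersion to a cartesian square.
\item[(S3)] For $w\geq0$ and $\Lambda$ finite, it is left Kan extended from smooth $\Z$-algebras as a functor on rings, and it lies in degrees $\leq w$ \'etale locally.
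\item[(S4)] For $\Lambda$ finite, let $M(w)$ be the motivic complex with coefficients in $\Lambda$ on smooth $\Z$-schemes, represented by Spitzweck's spectrum \cite{Spi}. Then $M(w)$ is the Nisnevich truncation $\tau^{\leq w}\RG_{\syn}(-;\Lambda(w))$, compatibly with products (\cite{Gei}, \cite[Theorem 1.8]{BM}).
\end{enumerate}

Let $G=\mathrm{Gal}(\mathbf{C}/\R)$, and let $(-)^{tG}$ denote the Tate construction. Restriction to real points maps $\RG_{\syn}(X;\Z_p(w))$ to $\RG(X(\R);\Z_p(w)^{tG})$. Following \cite[Appendix A]{FM}, we make the following definition.

\begin{defn}
For $w \in \Z$, we put
\[
\RG(\ol{X};\Z_p(w)):=\RG_{\syn}(X;\Z_p(w))\times_{\RG(X(\R);\Z_p(w)^{tG})}\RG(X(\R);\tau^{\leq w}\Z_p(w)^{tG}).
\]
These form a graded $E_\infty$-algebra. Its reduction modulo $p^r$ is denoted $\RG(\ol{X};\Z/p^r(w))$.
\end{defn}

Since $\widehat{H}^{w+1}(G;\Z_p(w))=0$, the truncation commutes with reduction. So for every $\Lambda$ there is a triangle
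\begin{equation}\label{eq: real}
\RG(\ol{X};\Lambda(w))\rightarrow\RG_{\syn}(X;\Lambda(w))\rightarrow\RG(X(\R);\tau^{>w}\Lambda(w)^{tG}).
\end{equation}
For $\Lambda=\Z_p$ the last term lies in degrees $\geq w+2$. Hence the Kummer map from $\G_m[-1]$ lifts uniquely to $\ol{X}$, and we have first Chern classes.

\begin{lemma}\label{lem: basic}
\begin{enumerate}
\item Property (S2) holds for $\RG(\ol{X};\Lambda(*))$.
\item We have $H^{2w+1}(\ol{X};\F_p(w))=0$ for $w<0$.
\item The group $H^{2w+1}(\ol{\Spec\Z};\Z_p(w))$ is $\Z_p$ for $w=1$ and $0$ otherwise. The group $H^{2w+2}(\ol{\Spec\Z};\Z_p(w))$ vanishes for all $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to treat the last term of \eqref{eq: real}, with $p=2$. The assertion on blow-ups is topological excision. The cohomology of $\Z_2(*)^{tG}$ is $\F_2[a^{\pm1},t^{\pm1}]$, where $a$ has degree $1$ and weight $1$, and $t$ has degree $0$ and weight $2$. The truncated ring is $\F_2[a^{\pm1},t]$, and $c_1(L)\equiv a\cdot w_1(L(\R))$ modulo $t$. Filtering by the cohomology of the coefficients reduces the projective bundle formula to the Leray-Hirsch theorem for real projective bundles.

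Part (2), and part (3) for $w<0$, follow from (S1) and \eqref{eq: real} for degree reasons. For $w=0,1$, part (3) is class field theory: on $\ol{\Spec\Z}$ the cohomology groups of $\Z$ are $\Z,0,0,\Z/2$, and those of $\G_m$ are $\{\pm1\},0,0,\Q/\Z$. For $w\geq2$, the complex $\RG(\ol{\Spec\Z};\Z/p^r(w))$ is an extension of the compactly supported cohomology of $\Z[1/p]$ and of contributions from $p$ and $\infty$. These lie in degrees at most $3$, $w+1$ and $w$ respectively. So the derived limit over $r$ lies in degrees $\leq \max(4,w+2)<2w+1$.
\end{proof}

As usual, the projective bundle formula yields Chern classes and computes the cohomology of Grassmannians. Thus if $Y$ is a product of Grassmannians over $\Z$, then the cohomology of $\ol{X\times Y}$ is free over that of $\ol{X}$, on finitely many polynomials in Chern classes
\[
\gamma_\alpha\in H^{2|\alpha|}(\ol{Y};\Z_p(|\alpha|)),\qquad \gamma_0=1,\quad |\alpha|>0 \text{ for } \alpha\neq0.
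\]
In particular, for all $w$,
\begin{equation}\label{eq: grass}
H^{2w+1}(\ol{Y};\Z_p(w))\text{ is torsion-free},\qquad H^{2w+2}(\ol{Y};\Z_p(w))=0.
\end{equation}

\subsection{Comparison with motivic cohomology}

Scheiderer's \emph{$b$-topology} \cite{Sch} has as covers the \'etale covers which are also surjective on real spectra. Its points are given by henselian local rings whose residue field is separably closed or real closed. Let $L_b$ denote hypersheafification for this topology. The three terms of \eqref{eq: real} are $b$-sheaves.

\begin{lemma}\label{lem: b}
Let $\Lambda$ be finite and $w\geq0$. On smooth $\Z$-schemes $\RG(\ol{(-)};\Lambda(w))=L_bM(w)$. On all schemes, it is $L_b$ of the left Kan extension of $M(w)$. These identifications are multiplicative.
\end{lemma}

\begin{proof}
The Nisnevich sheaf $M(w)$ lies in degrees $\leq w$, and the last term of \eqref{eq: real} lies in degrees $>w$. So the map of (S4) lifts uniquely, and multiplicatively, to $\ol{X}$. We compare stalks at an ind-smooth henselian local ring $R$. If the residue field is separably closed, both stalks are $\RG_{\syn}(R;\Lambda(w))$. If it is real closed, both are $\tau^{\leq w}\RG(G;\Lambda(w))$.

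A general henselian local ring has a simplicial resolution by ind-smooth henselian local rings with the same residue field, and this resolution computes the left Kan extension. The first kind of stalk commutes with its realization by (S3). The second kind is constant along it.
\end{proof}

\subsection{Traces}

We index Chow groups by Krull dimension.

\begin{prop}\label{prop: trace}
For $X$ projective and $a\in\CH_j(X)$ there is a map of complexes
\[
\int_a\co\RG(\ol{X};\Z_p(j))\rightarrow\Z_p[-2j-1].
\]
The induced maps $H^{2j+1}(\ol{X};\Lambda(j))\rightarrow\Lambda$ are additive in $a$, and satisfy
\[
\int_{f_*a}u=\int_af^*u,\qquad \int_{c_r(\cE)\cap a}u=\int_au\cdot c_r(\cE)
\]
for morphisms $f$ of projective schemes and vector bundles $\cE$.
\end{prop}

\begin{proof}
Choose a closed immersion $i\co X\hookrightarrow P$ into a product of projective spaces over $\Z$, of dimension $j+c$. The group $\CH_j(X)$ is the motivic cohomology of $P$ with supports in $X$, in degree $2c$ and weight $c$ (\cite{Lev}, \cite{Spi}). So $a$ is a map $i_*\mathbf{1}\rightarrow H\Z(c)[2c]$ of motivic spectra over $P$. It gives a cap product
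\[
i_*H\Z_X=H\Z\otimes i_*\mathbf{1}\rightarrow H\Z(c)[2c].
\]
The left Kan extension of $M(w)$ maps to the cohomology represented by $H\Z_X/p^r$. Evaluate on \'etale $P$-schemes and apply $L_b$, which commutes with $i_*$. By Lemma \ref{lem: b} we obtain, in the limit over $r$, a map
\[
\RG(\ol{X};\Z_p(j))\rightarrow\RG(\ol{P};\Z_p(j+c))[2c].
\]
Integrate over $P$, that is, take the coefficient of the top monomial in the projective bundle formula. Then apply the map $\RG(\ol{\Spec\Z};\Z_p(1))\rightarrow\Z_p[-3]$ of class field theory. This defines $\int_a$. Additivity and the formula for Chern classes hold already for the cap product.

Let $f\co X'\rightarrow X$, let $a \in \CH_j(X')$, and choose $X'\hookrightarrow P'$. We get two maps from $\RG(\ol{X})$ to $\RG(\ol{P})$. One is attached to $f_*a$. The other is $f^*$, followed by the map attached to $a$ and $X'\hookrightarrow P\times P'$, followed by integration over $P'$. Integration over $P'$ is given by the projective bundle formula both before and after applying $L_b$. So the two maps are sheafifications of maps of presheaves on $P$, and these agree by the projection formula in motivic cohomology. Taking $f=\mathrm{id}$ shows that $\int_a$ is independent of the embedding. The formula for general $f$ then follows.
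\end{proof}

If $X$ has pure dimension, we write $\int_X$ for the trace attached to its fundamental cycle.

\begin{remark}\label{rem: trace}
Let $x$ be a regular closed point of $X$, and let $\chi\in H^1(x;\Lambda)$. We have $\mathrm{cl}(x)\cap[X]=[x]$, and pushforward along $x\rightarrow\Spec\Z$ commutes with $L_b$. Hence $\int_X\chi\cdot\mathrm{cl}(x)$ is the image of $\chi$ under the Gysin isomorphism $H^1(x;\Lambda)\rightarrow H^3(\ol{\Spec\Z};\Lambda(1))$. In the settings of \cite{Fen}, \cite{CF} and \cite{Sat} the top cohomology group is free of rank one. There $\int_X$ is therefore the usual trace up to a unit, which does not affect our statements.
\end{remark}

\subsection{The Artin-Tate pairing}

Let $X$ be projective of pure dimension $2d$.

\begin{defn}
Let $y,y'\in H^{2d+1}(\ol{X};\Z_p(d))_{\tors}$. Choose $r$ and $x\in H^{2d}(\ol{X};\Z/p^r(d))$ with Bockstein $y$. We put
\[
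\langle y,y'\rangle_{\AT}:=\frac{1}{p^r}\int_Xx\cdot y'\in\Q_p/\Z_p.
\]
This is independent of the choices, because the $\Z_p$-valued trace kills torsion.
\end{defn}

For a graded $E_\infty$-algebra $A$ over $\F_2$, the Tate diagonal gives a natural map of spectra
\begin{equation}\label{eq: Sq}
\Sq^{2d}\co A(d)\rightarrow(A(d)\otimes A(d))^{tC_2}\rightarrow A(2d)^{tC_2}\rightarrow A(2d)[2d].
\end{equation}
The last arrow extracts a coefficient of a Laurent series in the generator of $H^1(C_2;\F_2)$. On cohomology this is the usual Steenrod square (cf. \cite[\S IV.1]{NS}). It sends $[u]$ to $[u^2]$ in degree $2d$, and to $[u\smile_1u]$ in degree $2d+1$. The next statement is Feng's identity \cite[\S 4]{Fen} in our setting.

\begin{prop}\label{prop: identity}
If $p$ is odd then $\langle y,y\rangle_{\AT}=0$. If $p=2$ and $\ol{y}$ is the reduction of $y$ modulo $2$, then
\[
\langle y,y\rangle_{\AT}=\frac12\int_X\Sq^{2d}(\ol{y}).
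\]
\end{prop}

\begin{proof}
Represent $\RG(\ol{X};\Z_p(d))$ by a complex $K$ of free abelian groups. The product and the trace give a map $(K\otimes K)_{hC_2}\rightarrow\Z_p[-4d-1]$, and hence $\Z_p$-valued forms $b_i(u,v)=\int_Xu\smile_iv$. Let $v$ be a cocycle representing $y$, and write $p^rv=\partial u$. Then $\langle y,y\rangle_{\AT}=p^{-r}b_0(u,v)$.

Since $b_0$ kills $\partial(u\otimes u)$, we have $b_0(v,u)=-b_0(u,v)$. The homotopy formula for $\smile_1$, applied to $u\otimes v$, gives $b_0(u,v)-b_0(v,u)=\pm p^rb_1(v,v)$. Therefore $p^{-r}b_0(u,v)=\pm\frac12b_1(v,v)$.
\end{proof}

\section{Operations on differential forms}\label{sec: forms}

In this section $k=\ol{\F}_2$. A \emph{presheaf} is a functor from smooth $k$-algebras to complexes of $\F_2$-vector spaces, considered in the derived category. Tensor products are derived, and $\otimes$ and $\RHom$ of presheaves are over $\F_2$ unless we indicate otherwise. We use homological degrees. A complex is \emph{$N$-connective} if its homology vanishes in degrees $<N$.

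Let $Z^a$ and $B^a$ be the closed and the exact forms in $\Omega^a$. We let $\cO$ act on them through the Frobenius $F$. The inclusion $\iota$ and the Cartier operator $C$ give exact sequences of $\cO$-modules
\begin{equation}\label{eq: cartier}
0\rightarrow Z^a\xrightarrow{\iota}F_*\Omega^a\rightarrow B^{a+1}\rightarrow0,\qquad
0\rightarrow B^a\rightarrow Z^a\xrightarrow{C}\Omega^a\rightarrow0.
\end{equation}
The fiber $\nu^a$ of $\iota-C\co Z^a\rightarrow\Omega^a$ computes the \'etale cohomology of $\Omega^a_{\log}$.

For a smooth affine $k$-scheme $X$, let $[X]$ be the presheaf $R\mapsto\F_2[X(R)]$. Let $T$ be the complex $[\G_m]\rightarrow[\A^1]\oplus[\A^1]$ given by the standard cover of $\PP^1$, reduced at the point $1$ and placed in degrees $0,-1$. The form $d\log t$ defines maps
\[
u\co T\otimes M^a\rightarrow M^{a+1}\qquad\text{for }M=\Omega,Z,B,\nu,
\]
which are compatible with \eqref{eq: cartier}. Let $Q(M^a)$ be the cone of $u$. The goal of this section is:

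\begin{thm}\label{thm: suspension}
For $w\geq1$ and $m\leq2w$ we have $\RHom(Q(\nu^w),\Omega^m)=0$.
\end{thm}

\subsection{Hodge homology}

Call a presheaf \emph{almost finite} if it has a bounded below resolution whose terms are finite sums of presheaves $[X]$. This property is preserved by cones, retracts, tensor products and realizations of connective simplicial objects. The presheaf $\cO$ is almost finite, by the Breen-Deligne resolution (see also \cite[\S 10]{FLS}). Hence an $\cO$-module is almost finite if and only if it has a bounded below resolution by finite sums of modules $\cO\otimes[X]$.

Let $\HH=\cO\otimes_{\cO\otimes\cO}\cO$ be the Hochschild complex. It is almost finite, and its homology in degree $a$ is $\Omega^a$. We will use two Koszul complexes, in which $S^a:=\Sym^a\Omega^1$ and the tensor products are over $\cO$:
\begin{align}
\cdots\rightarrow\Omega^2\otimes S^{a-2}\rightarrow\Omega^1\otimes S^{a-1}\rightarrow S^a&\rightarrow0,\label{eq: koszul 1}\\
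\cdots\rightarrow F^*\Omega^2\otimes S^{a-4}\rightarrow F^*\Omega^1\otimes S^{a-2}\rightarrow S^a\rightarrow\Omega^a&\rightarrow0.\label{eq: koszul 2}
\end{align}
Both are exact for $a\geq1$. The second is attached to the squaring map $q\co F^*\Omega^1\rightarrow S^2$.

\begin{lemma}
The presheaves $\Omega^a$, $S^a$, $Z^a$ and $B^a$ are almost finite.
\end{lemma}

\begin{proof}
Say that a connective $\cO$-module is $N$-finite if it has a resolution by sums of modules $\cO\otimes[X]$ which is finite in degrees $<N$. This holds trivially for $N=0$. Suppose that $\Omega^1$ is $N$-finite.

If $J$ is a finite disjoint union of representable presheaves of sets, then $\bigwedge^a\F_2[J]$ is the complex of homotopy $\Sigma_a$-orbits of $\F_2[J^a]/\F_2[\text{fat diagonal}]$. So it is almost finite. Applying $\bigwedge^a$ to a simplicial resolution of $\Omega^1$, we see that every $\Omega^a$ is $N$-finite. Then $\tau_{\geq2}\HH$ is $(N+2)$-finite. Since $\Omega^1[1]$ is the cone of $\tau_{\geq2}\HH\rightarrow\tau_{\geq1}\HH$, the module $\Omega^1$ is $(N+2)$-finite. By induction all $\Omega^a$ are almost finite. The rest follows from \eqref{eq: koszul 1} and \eqref{eq: cartier}.
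\end{proof}

For $M$ almost finite, put
\[
H_j(M):=\RHom(M,\Omega^j)^\vee,\qquad h(M):=H_0(M).
\]
These are complexes of linearly compact $k$-vector spaces, and we use the completed tensor product for them. The graded functor $H=(H_j)_{j\geq0}$ is symmetric monoidal, by the K\"unneth formula for $\Omega^*(X\times X')$. It preserves connectivity, and realizations of connective simplicial objects. We call $M$ \emph{acyclic} if $h(M)=0$.

\begin{prop}\label{prop: maclane}
The ring $h(\cO)$ is a product $\prod_{n\geq0}A_n$, where $\pi_*A_n=k[\sigma_n]$ and $\sigma_n$ has degree $2^{n+1}$. The augmentation of $A_n$ is given by $F^n\co\cO\rightarrow\cO$. The Frobenius of $\cO$ induces maps $A_{n+1}\rightarrow A_n$ sending $\sigma_{n+1}$ to $\sigma_n^2$.
\end{prop}

\begin{proof}
We have $\Ext^i(\cO,\cO)=k\otimes\bigoplus_m\Ext^i(\mathrm{Id},\Sym^m)$, where the last groups are taken among functors on $\F_2$-vector spaces. By Breen \cite{Bre} and Franjou-Lannes-Schwartz \cite{FLS}, the group $\Ext^i(\mathrm{Id},\Sym^m)$ is $\F_2$ if $m=2^n$ and $2^{n+1}\mid i$, and it vanishes otherwise. Moreover the Frobenius $\Sym^{2^n}\rightarrow\Sym^{2^{n+1}}$ induces surjections. The maps $F^n$ are multiplicative, so we get the product decomposition. We also get injections $\pi_*A_{n+1}\rightarrow\pi_*A_n$, which identify $\pi_*A_n$ with the part of $\pi_*A_0$ in degrees divisible by $2^{n+1}$.

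It remains to see that $\pi_*A_0$ is a polynomial ring. Let $\Sph$ be the sphere spectrum. The dual of $h(\F_2\otimes_{\Sph}\cO)$ is the limit over $i$ of the reduced complexes $\RG(K(\G_a,i),\cO)[i]$. The part of polynomial degree $1$ in each of these is $k$. Since $\cO=(\F_2\otimes_{\Sph}\cO)\otimes_{\F_2\otimes_{\Sph}\F_2}\F_2$, we find
\[
A_0=k\otimes_{k\otimes(\F_2\otimes_{\Sph}\F_2)}k=k\otimes\mathrm{THH}(\F_2).
\]
By B\"okstedt's theorem \cite{Bok}, its homotopy is polynomial on a class of degree $2$.
\end{proof}

Let $e_n$ be the unit of $A_n$. For an almost finite $\cO$-module $M$ we have $H(M)=\prod_ne_nH(M)$. We also have $e_nH(F_*M)=e_{n-1}H(M)$, with $e_{-1}=0$. Put
\[
G_n(M):=H(M)\otimes_{H(\cO)}k,
\]
using the augmentation of $A_n$. This functor is symmetric monoidal for $\otimes_{\cO}$. By the bar resolution, its part of grade $j$ is dual to $\RHom_{\cO}(F^{n*}M,\Omega^j)$. We write $g_n$ for its part of grade $0$. Note that $g_n(F^*M)=g_{n+1}(M)$.

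\begin{lemma}\label{lem: nakayama}
Let $M$ be an almost finite $\cO$-module. If $\RHom_{\cO}(F^{n*}M,\Omega^j)=0$ for all $n\geq0$ and $j\leq m$, then $H_j(M)=0$ for $j\leq m$.
\end{lemma}

\begin{proof}
Let $j$ be minimal with $H_j(M)\neq0$, and choose $n$ with $e_nH_j(M)\neq0$. The part of grade $j$ of $G_n(M)$ is $e_nH_j(M)\otimes_{A_n}k$. The lowest homology group of $e_nH_j(M)$ survives in it.
\end{proof}

\subsection{Operations with values in functions}

Let $s_n\in\pi_{2^{n+1}}g_n(\Omega^1)$ be the image of $\sigma_n$ under the map induced by the de Rham differential $\cO\rightarrow\Omega^1$. We write $ks$ for a copy of $k$ in the degree of a class $s$.

\begin{prop}\label{prop: weight 0}
We have $g_n(\Omega^1)=ks_n$, and $g_n(\Omega^a)=0$ for $a\geq2$.
\end{prop}

\begin{proof}
We have $g_n(\HH)=k\otimes_{A_n}k$, which is spanned by $1$ and the suspension of $\sigma_n$. The latter maps to the suspension of $s_n$ under $\tau_{\geq1}\HH\rightarrow\Omega^1[1]$. Hence
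\begin{equation}\label{eq: HH}
\mathrm{cone}(ks_n\rightarrow g_n(\Omega^1))=g_n(\tau_{\geq2}\HH).
\end{equation}
It therefore suffices to prove, by induction on $N$, that $g_n(\Omega^a)$ is $N$-connective for all $n\geq0$ and $a\geq2$. This is clear for $N=0$. Assume it for $N$.

Then \eqref{eq: HH} is $(N+2)$-connective. By \eqref{eq: koszul 1}, the cone of $g_n(\Omega^1)\otimes g_n(S^{a-1})\rightarrow g_n(S^a)$ is $(N+1)$-connective. By induction on $a$, it follows that
\begin{equation}\label{eq: sym}
\mathrm{cone}(ks_n^a\rightarrow g_n(S^a))\text{ is $(N+1)$-connective.}
\end{equation}
Now let $a\geq2$, and let $W$ be the cone of the map $ks_{n+1}s_n^{a-2}\rightarrow g_n(S^a)$ induced by $q$. By \eqref{eq: koszul 2}, \eqref{eq: sym} and the induction hypothesis for $g_{n+1}$, the map $W\rightarrow g_n(\Omega^a)$ has an $(N+2)$-connective cone. So we must show that $W$ is $(N+1)$-connective. If $2^{n+2}>N$, this follows at once from \eqref{eq: sym}. If $2^{n+2}\leq N$, it follows from \eqref{eq: sym} as soon as we know that
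\begin{equation}\label{eq: square}
q(s_{n+1})=s_n^2.
\end{equation}

Let $I$ be the kernel of $\cO\otimes\cO\rightarrow\cO$, viewed as an $\cO$-module through the first factor. Thus $I/I^2=\Omega^1$ and $I^2/I^3=S^2$. The map $f\mapsto1\otimes f$ induces a ring homomorphism
\[
\rho\co\pi_*h(\cO)\rightarrow\pi_*g_n((\cO\otimes\cO)/I^3)=k\oplus\pi_*g_n(I/I^3).
\]
In positive degrees $\rho$ is also induced by $\delta(f)=1\otimes f-f\otimes1$. Since $\rho(\sigma_n)$ lifts $s_n$, the image of $s_n^2$ in $\pi_*g_n(I/I^3)$ is $\rho(\sigma_n)^2$. Since $\delta(f)^2=\delta(f^2)$, the image of $q(s_{n+1})$ is $\rho(F\sigma_{n+1})=\rho(\sigma_n^2)$. So the two sides of \eqref{eq: square} differ by a boundary from $\pi_{2^{n+2}+1}g_n(\Omega^1)$. This group vanishes, because \eqref{eq: HH} is $(N+2)$-connective and $2^{n+2}\leq N$.
\end{proof}

\begin{cor}\label{cor: acyclic}
For $a\geq2$, the presheaves $\Omega^a$, $Z^a$ and $B^a$ are acyclic.
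\end{cor}

\begin{proof}
For $\Omega^a$ we apply Lemma \ref{lem: nakayama}. By \eqref{eq: cartier}, it remains to treat $B^2$. That is, we must show that $\iota\co h(Z^1)\rightarrow h(\Omega^1)$ is an isomorphism.

Put $x_n=e_nh(\Omega^1)$ and $z_n=e_nh(Z^1)$. Then $\iota$ maps $z_n$ to $x_{n-1}$, and $C$ maps $z_n$ to $x_n$. By Proposition \ref{prop: weight 0} and the argument of Lemma \ref{lem: nakayama}, $x_n$ is a free $A_n$-module on a class of degree $2^{n+1}$. So it has one class in each positive degree divisible by $2^{n+1}$. For $n\geq1$, the complex $e_nh(B^1)$ is the cone of $A_n\rightarrow A_{n-1}$. It has one class in each degree which is an odd multiple of $2^n$. Hence $z_n$ and $x_{n-1}$ have the same Betti numbers for $n\geq1$. In each degree, only finitely many $n$ contribute.

On the other hand $\nu^1$ is acyclic. Indeed, it is $\G_m/2$ \'etale locally. Since $\RG(B\G_m,\cO)=k$, the same holds for all higher deloopings of $\G_m$, and so $\Ext^*_{\Z}(\G_m,\cO)=0$. Therefore $\iota-C\co\prod z_n\rightarrow\prod x_n$ is an isomorphism. Counting dimensions gives $z_0=0$. In each degree, $\iota-C$ is then an invertible triangular matrix with diagonal $\iota$. So $\iota$ is invertible.
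\end{proof}

\subsection{Passage to tangent bundles}

Let $V$ be a finite-dimensional $k$-vector space, and let $k\oplus V$ be the trivial square-zero extension. For an $\cO$-module $M$, let $LM$ be its left Kan extension to all $k$-algebras. We put
\[
M_V(R):=LM(R\otimes_k(k\oplus V))\otimes_{R\otimes_k(k\oplus V)}R.
\]
The functor $M\mapsto M_V$ commutes with colimits and with $F^*$. It sends $\cO\otimes[X]$ to $\cO\otimes[TX\otimes V]$, and the ring of functions on $TX\otimes V$ is $\Sym(\Omega^1_X\otimes V^\vee)$. So for $M$ almost finite we have, functorially in $V$,
\begin{equation}\label{eq: jets}
\bigoplus_{j\geq0}\RHom_{\cO}(F^{n*}M,\Sym^j(\Omega^1\otimes_kV^\vee))=\RHom_{\cO}(F^{n*}M_V,\cO).
\end{equation}
An element $\lambda\in k^\times$, acting on $V$, acts on the $j$th summand by $\lambda^j$.

To return to differential forms, let $V_\bullet^\vee$ be the simplicial vector space corresponding to $k[1]$. By d\'ecalage,
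\begin{equation}\label{eq: decalage}
|\Sym^j(\Omega^1\otimes_kV_\bullet^\vee)|=\Omega^j[j].
\end{equation}
The normalized complex on the left has length $j$. Its terms are summands of modules $\Sym^j(\Omega^1\otimes_kV^\vee)$.

\begin{lemma}\label{lem: jets}
Let $a\geq1$.
\begin{enumerate}
\item We have $\RHom_{\cO}(F^{n*}\Omega^a,\Omega^j)=0$ for $j<2^n(a-1)$.
\item Each group $\Ext^i_{\cO}(\Omega^a,\Omega^{a+b})$ is finite-dimensional. For fixed $i$ and $b$, its dimension is independent of $a\geq b+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fl(V)$ be the fiber of the cotangent complex of $k\oplus V$ at the closed point. It is graded by \emph{weight}, that is, by polynomial degree in $V$, and its homology groups are finite-dimensional. We have $\fl(V)=V\oplus\fl'(V)$, where $\fl'(V)$ has weights $\geq2$. Using derived exterior powers, the K\"unneth formula for cotangent complexes gives
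\[
(\Omega^a)_V=\bigoplus_i\Omega^i\otimes_k{\textstyle\bigwedge^{a-i}}\fl(V).
\]
By Proposition \ref{prop: weight 0}, only $i=0,1$ contribute to \eqref{eq: jets}. These terms have weights $s\geq a-1$. The element $\lambda$ acts on the contribution of weight $s$ by $\lambda^{2^ns}$. As $k$ is infinite, this contribution is the summand with $j=2^ns$. With \eqref{eq: decalage}, this proves (1).

For $n=0$ we find, functorially in $V$,
\[
\RHom_{\cO}(\Omega^a,\Sym^j(\Omega^1\otimes_kV^\vee))=({\textstyle\bigwedge^a}\fl(V))_j^\vee\oplus({\textstyle\bigwedge^{a-1}}\fl(V))_j^\vee[-2],
\]
where the subscript denotes the weight. With \eqref{eq: decalage}, this gives the finiteness in (2). Now write $\bigwedge^a\fl=\bigoplus_r\bigwedge^{a-r}V\otimes\bigwedge^r\fl'$, substitute $V_\bullet$, and realize. We have $|\bigwedge^iV_\bullet^\vee|=k[i]$. Putting $W_{r,b}:=|(\bigwedge^r\fl'(V_\bullet))_{r+b}^\vee|[-r]$, we obtain
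\[
\RHom_{\cO}(\Omega^a,\Omega^{a+b})[b]\cong\bigoplus_{r\leq a}W_{r,b}\ \oplus\bigoplus_{r\leq a-1}W_{r,b+1}[-3].
\]
Since $\bigwedge^r\fl'$ has weights $\geq2r$, we have $W_{r,b}=0$ for $r>b$. So the right side is independent of $a\geq b+2$.
\end{proof}

\begin{lemma}\label{lem: large a}
If $a\geq2m+2$, then $H_j(Z^a)=H_j(B^a)=0$ for $j\leq m$.
\end{lemma}

\begin{proof}
We have $H_j(\Omega^a)=0$ by Lemmas \ref{lem: jets} and \ref{lem: nakayama}, so it suffices to treat $Z^a$.

Let $P$ be a polynomial $k$-algebra on finitely many generators of positive weight. The part of weight $s$ of its de Rham complex involves only $i$-forms with $i\leq s$. It is a direct sum of shifts of $k$ and of $k\xrightarrow{\sim}k$. Hence the part of weight $s$ of $R\mapsto Z^a(R\otimes_kP)$ is a sum of modules $Z^{a-i}$ and $F_*\Omega^{a-i}$ with $i\leq s$. By Corollary \ref{cor: acyclic}, it is acyclic for $s\leq a-2$. The Koszul resolution of $k$ over $P$ gives the same conclusion for $R\mapsto Z^a(R\otimes_kP)\otimes_{R\otimes_kP}R$.

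Resolve $k\oplus V$ simplicially by such algebras $P$. We find that the part of weight $s$ of $(Z^a)_V$ contributes nothing to \eqref{eq: jets} when $s\leq a-2$. On this part $\lambda$ multiplies forms by $\lambda^s$, which is the action of the scalar $\lambda^{s/2}\in\cO$. So the $j$th summand of \eqref{eq: jets} comes from the weight $s$ with $2^{n-1}s=j$. For $j\leq m$ we have $s\leq2m\leq a-2$, and the summand vanishes. We conclude by \eqref{eq: decalage} and Lemma \ref{lem: nakayama}.
\end{proof}

\subsection{Proof of the suspension theorem}

\begin{prop}\label{prop: Omega}
For $a\geq1$ and $m\leq2a-2$ we have $H_m(Q(\Omega^a))=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem: nakayama}, it suffices to show that $\RHom_{\cO}(F^{n*}Q(\Omega^a),\Omega^m)=0$ for all $n$ and all such $m$. The Hodge cohomology of $\PP^1$ shows that, for every $\cO$-module $M$, the map $\phi\mapsto u\circ(1\otimes\phi)$ is an isomorphism
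\begin{equation}\label{eq: P1}
\RHom_{\cO}(M,\Omega^{m-1})\xrightarrow{\sim}\RHom_{\cO}(T\otimes M,\Omega^m).
\end{equation}
For $n\geq1$, both terms of the cone therefore contribute zero, by Lemma \ref{lem: jets}(1).

For $n=0$, we must prove the bijectivity of the map
\[
\ell\co\Ext^*_{\cO}(\Omega^{a+1},\Omega^m)\rightarrow\Ext^*_{\cO}(\Omega^a,\Omega^{m-1})
\]
characterized by $\phi\circ u=u\circ(1\otimes\ell\phi)$. By Lemma \ref{lem: jets}(2), with $b=m-a-1$, source and target have the same finite dimension in each degree. So it suffices to see that $\ell$ is surjective.

For $\phi\in\Ext^*_{\cO}(\Omega^i,\Omega^j)$ and $r\geq0$, let $E_r\phi$ be the composite
\[
\Omega^{i+r}\xrightarrow{\Delta}\Omega^i\otimes_{\cO}\Omega^r\xrightarrow{\phi\otimes1}\Omega^j\otimes_{\cO}\Omega^r[*]\xrightarrow{\wedge}\Omega^{j+r}[*],
\]
where $\Delta$ is the coproduct of the exterior algebra. For a $1$-form $\theta$ we have $\Delta(\theta\omega)=(\theta\otimes1+1\otimes\theta)\Delta(\omega)$. Taking $\theta=d\log t$ gives
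\[
\ell E_r=E_r\ell+E_{r-1}\qquad(r\geq1).
\]
Here $\ell\phi=0$ if $i=0$ or $j=0$. Thus the sum $\psi=\sum_{r\geq1}E_r\ell^{r-1}\phi$ is finite. Since we are in characteristic $2$, the sum for $\ell\psi$ telescopes to $E_0\phi=\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: suspension}]
Fix $m\leq2w$. By Proposition \ref{prop: Omega}, $H_m(Q(\Omega^a))=0$ for all $a\geq w+1$. By Lemma \ref{lem: large a}, $H_m(Q(B^a))=0$ for large $a$. Descending induction using \eqref{eq: cartier} gives $H_m(Q(B^{w+1}))=0$. Hence
\[
\iota^*\co\Ext^*(Q(\Omega^w),\Omega^m)\rightarrow\Ext^*(Q(Z^w),\Omega^m)
\]
is an isomorphism. The idempotents $e_n$ decompose both groups into direct sums over $n\geq0$. The map $\iota^*$ raises $n$ by one, while $C^*$ preserves it. So $(\iota^*)^{-1}C^*$ is locally nilpotent, and $\iota^*-C^*$ is an isomorphism.
\end{proof}

\section{Stable Steenrod squares over the integers}\label{sec: stable}

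In this section $\Lambda=\F_2$. Maps are maps of sheaves of spectra, and are not assumed to be $\F_2$-linear.

\subsection{The generic fiber}

Over $\Q$, Voevodsky's operation \cite{Voe03} is represented by a map of motivic spectra \cite[Theorem 1.1]{HKO}. So it gives maps
\[
\Sq^{2d}_{\mathrm{mot}}\co M(w)\rightarrow M(w+d)[2d]
\]
which commute with $\PP^1$-suspension. It squares classes of degree $2d$ and weight $d$ on any pointed motivic space \cite[\S 9]{Voe03}.

\begin{lemma}\label{lem: char 0}
On smooth $\Q$-schemes, the maps $\Sq^{2d}_{\mathrm{mot}}$ and $\Sq^{2d}$ from $M(d)$ to $M(2d)[2d]$ are homotopic.
\end{lemma}

\begin{proof}
Let $K_i=\Omega^\infty(M(d)[2d+i])$. Then $K_{i+1}=BK_i$, and $M(d)[2d]$ is the colimit of the spectra $\Sigma^{-i}\Sigma^\infty K_i$. Let $\mathcal{C}(e,i)$ be the class of motives generated under colimits and extensions by the $\F_2(b)[2b+i]$ with $b\geq e$.

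By \cite[Corollary 3.28]{Voe10}, the reduced motive of $K_0$ is a sum of objects $\F_2(b)[a]$ with $b\geq d$ and $a\geq2b$. So it lies in $\mathcal{C}(d,0)$. The bar construction filters the cofiber of $\Sigma K_i\rightarrow K_{i+1}$ with graded pieces $\Sigma^sK_i^{\wedge s}$, $s\geq2$. By induction, the motive of $K_i$ lies in $\mathcal{C}(d,i)$, and that of the cofiber lies in $\mathcal{C}(2d,2i+2)$.

The motivic cohomology of $\Q$ vanishes in negative weights and is $\F_2$ in weight $0$. So the mapping spectrum from the cofiber to $M(2d)[4d+i+1]$ has homotopy only in negative degrees. It follows that a map $M(d)[2d]\rightarrow M(2d)[4d]$ is determined up to homotopy by its restriction to $K_0$. Both of our maps restrict to the square of the universal class.
\end{proof}

\subsection{The closed fibers}

On smooth $\Z$-schemes, put $\cS(w)=L_bM(w)$. Let $\cS'(w)$ be $L_b$ of the presheaf $X\mapsto M(w)(X_{\Q})$. Applying $L_b$ to the localization triangle of motivic cohomology (\cite{Lev}, \cite{Spi}) gives, for $m\geq1$, a triangle
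\[
\cS(m)\xrightarrow{\kappa}\cS'(m)\rightarrow\cK(m),\qquad \cK(m)(X)=\bigoplus_{l\text{ prime}}\RG_{\syn}(X_{\F_l};\F_2(m-1))[-1].
\]
The map $\kappa$ is a map of graded $E_\infty$-algebras. Write $\Sigma_{\PP}$ for $\Sigma^\infty\PP^1\otimes(-)[-2]$. Let $u\co\Sigma_{\PP}\cS(w)\rightarrow\cS(w+1)$ be multiplication by $c_1(\cO(1))$, and let $Q_w$ be its cofiber.

\begin{lemma}\label{lem: obstruction}
For $w\geq1$ and $1\leq m\leq2w+1$, the mapping spectrum from $Q_w$ to $\cK(m)$ vanishes.
\end{lemma}

\begin{proof}
It suffices to prove this for $\F_2$-linear maps. Indeed, the Postnikov filtration of $\F_2\otimes_{\Sph}\F_2$ filters $\F_2\otimes_{\Sph}Q_w$ with graded pieces that are sums of shifts of $Q_w$. The terms of this filtration are increasingly connective, while $\cK(m)$ lies in non-negative cohomological degrees. As $\cK(m)$ is an \'etale sheaf, we may also replace $\cS(w)$ by its \'etale sheafification, which is syntomic cohomology.

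Let $\cK'$ be the sum of the terms with $l$ odd. It depends only on $X[1/2]$, where syntomic cohomology is that of the constant sheaf $\F_2$. So $\RHom(Q_w,\cK')$ is the fiber of multiplication by $c_1(\cO(1))$ from $\cK'(\Z[1/2])$ to the reduced part of $\cK'(\PP^1_{\Z[1/2]})[2]$. This map is an isomorphism.

The term with $l=2$ is a shift of the \'etale cohomology of $\Omega^{m-1}_{\log}$ on $X_{\F_2}$. By the Cartier sequences, it is built in finitely many steps from the sheaves $X\mapsto\RG(X_{\F_2},\Omega^j)$ with $j\leq m-1\leq2w$. Each of these is a retract of $X\mapsto\RG(X_k,\Omega^j)$, where $k=\ol{\F}_2$. By adjunction, maps from $Q_w$ to this last sheaf are maps to $\Omega^j$ from the left Kan extension of $Q_w$, restricted to smooth $k$-algebras. By (S3) and (S1), that restriction is a shift of $Q(\nu^w)$, up to sheafification. Now apply Theorem \ref{thm: suspension}.
\end{proof}

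\subsection{Proof of Theorem \ref{thm: stable}}

We construct, for $w\geq d$, maps $\Phi_w\co\cS(w)\rightarrow\cS(w+d)[2d]$ such that
\[
\Phi_d=\Sq^{2d},\qquad\kappa\circ\Phi_w\simeq\Sq^{2d}_{\mathrm{mot}}\circ\,\kappa,\qquad\Phi_{w+1}\circ u\simeq u\circ\Sigma_{\PP}\Phi_w.
\]
For $w=d$, the second condition holds by Lemma \ref{lem: char 0} and the naturality of \eqref{eq: Sq}. Given $\Phi_w$, the second condition provides a commutative square
\[
\begin{array}{ccc}
\Sigma_{\PP}\cS(w)&\xrightarrow{\ u\circ\Sigma_{\PP}\Phi_w\ }&\cS(w+d+1)[2d]\\[2pt]
{\scriptstyle u}\big\downarrow&&\big\downarrow{\scriptstyle\kappa}\\[2pt]
\cS(w+1)&\xrightarrow{\ \Sq^{2d}_{\mathrm{mot}}\circ\,\kappa\ }&\cS'(w+d+1)[2d].
\end{array}
\]
The obstruction to a diagonal filler is the induced map on vertical cofibers, $Q_w\rightarrow\cK(w+d+1)[2d]$. Since $w+d+1\leq2w+1$, it vanishes by Lemma \ref{lem: obstruction}. We take $\Phi_{w+1}$ to be a filler.

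Finally we apply left Kan extension and $L_b$, both of which commute with $\Sigma_{\PP}$. By Lemma \ref{lem: b}, this extends the $\Phi_w$ to all schemes, compatibly with $u$. The same lemma shows that a map out of $\RG(\ol{(-)};\F_2(d))$ to a $b$-sheaf is determined by its restriction to smooth schemes. So the extension of $\Phi_d$ is $\Sq^{2d}$. \qed

\section{The obstruction to being alternating}\label{sec: alternating}

\subsection{Stable operations and Thom classes}

We fix $d\geq1$.

\begin{defn}
A \emph{stable operation of weight $b\in\Z$} is a family of additive maps
\[
\phi\co H^{2w+1}(\ol{X};\F_2(w))\rightarrow H^{2w+2b+1}(\ol{X};\F_2(w+b)),\qquad w\geq d,
\]
which are natural in $X$ and satisfy $\phi(yh)=\phi(y)h$ on $X\times\PP^1$.
\end{defn}

Let $\cE$ be a vector bundle of rank $c\geq1$ on $X$, and let $\PP(\cE)$ be its scheme of lines. The \emph{Thom class} is the class $U_{\cE}=c_c(\cE\otimes\cO(1))$ on $\PP(\cE\oplus\cO)$. By the projective bundle formula, restriction from $\PP(\cE\oplus\cO)$ to $\PP(\cE)$ is surjective on cohomology. Its kernel is free on $U_{\cE}$ over the cohomology of $\ol{X}$.

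\begin{lemma}\label{lem: thom}
Let $\cE$ be a vector bundle on a product of Grassmannians $Y$, and let $\phi$ be a stable operation of weight $b$. There are stable operations $\phi_\alpha$ of weight $b-|\alpha|$, with $\phi_0=\phi$, such that on $X\times\PP(\cE\oplus\cO)$ we have
\[
\phi(y\,U_{\cE})=\sum_\alpha\phi_\alpha(y)\,\gamma_\alpha\,U_{\cE}.
\]
\end{lemma}

\begin{proof}
The left side vanishes on $X\times\PP(\cE)$, so it has a unique expansion of this form. By uniqueness, the $\phi_\alpha$ are stable operations. Restricting to a $\Z$-point of $Y$, we see that the assertion $\phi_0=\phi$ amounts to
\begin{equation}\label{eq: Pc}
\phi(yh^c)=\phi(y)h^c\quad\text{on }X\times\PP^c.
\end{equation}
We prove this for all $\phi$ by induction on $c$. The case $c=1$ is the definition, so the lemma holds for line bundles.

For $c>1$, both sides of \eqref{eq: Pc} are multiples of $h^c$. The blow-up of $\PP^c$ at a $\Z$-point is the bundle $\PP(\cO(1)\oplus\cO)$ over $\PP^{c-1}$. On it $h^c$ becomes $\eta^{c-1}U$, where $\eta$ is the hyperplane class of $\PP^{c-1}$ and $U=U_{\cO(1)}$. So we may check \eqref{eq: Pc} on the blow-up. By the case of line bundles and the induction hypothesis,
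\[
\phi(y\eta^{c-1}U)=\sum_i\phi_i(y\eta^{c-1})\eta^iU=\sum_i\phi_i(y)\eta^{c-1+i}U=\phi(y)\eta^{c-1}U.\qedhere
\]
\end{proof}

\subsection{A vanishing theorem of Wu type}

\begin{thm}\label{thm: wu}
Let $X$ be projective of pure dimension $n$, and let $y\in H^{2d+1}(\ol{X};\Z_2(d))$ be a torsion class. Let $\phi$ be a stable operation of weight $b$. Let $g\co X\rightarrow Y$ be a map to a product of Grassmannians, and let $\gamma\in H^{2r}(\ol{Y};\F_2(r))$ with $d+b+r=n$. Then
\[
\int_X\phi(\ol{y})\cdot g^*\gamma=0.
\]
\end{thm}

\begin{proof}
We fix $X$ and $y$, and use induction on $b$. For $b<-d$ we have $\phi(\ol{y})=0$, by Lemma \ref{lem: basic}(2).

Embed $X$ over $Y$ in $P=Y\times\PP^e$, with $e$ large. This is a regular immersion, of codimension $c\geq1$ say, with normal bundle $\mathcal{N}$. Let $D$ be the blow-up of $P\times\PP^1$ along $X\times\infty$. Its fiber over $0$ is $P$. Its fiber over $\infty$ is the union of $E=\PP(\mathcal{N}\oplus\cO)$ and the blow-up $P'$ of $P$ along $X$, which meet in $\PP(\mathcal{N})$. Applying Lemma \ref{lem: basic}(1) to the two blow-ups gives a triangle of relative cohomology complexes
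\begin{equation}\label{eq: deformation}
\RG(\ol{P\times\PP^1},\ol{P\times\infty})\rightarrow\RG(\ol{D},\ol{P'})\rightarrow\RG(\ol{E},\ol{\PP(\mathcal{N})}).
\end{equation}
We take coefficients in $\Z_2(w)$, where $w=d+c$. The first term is then $\RG(\ol{P};\Z_2(w-1))[-2]$, embedded by multiplication by $h$. Its classes restrict to zero on $P\times0$.

The class $yU_{\mathcal{N}}$ lies in $H^{2w+1}$ of the third term. Its boundary lies in $H^{2w}(\ol{P};\Z_2(w-1))$, which vanishes by \eqref{eq: grass}. So it lifts to a class $z$ on $(\ol{D},\ol{P'})$. Since $y$ is torsion, a non-zero multiple of $z$ comes from the first term of \eqref{eq: deformation}. Hence $z|_{P\times0}$ is torsion, and by \eqref{eq: grass} it is zero. We have found $z\in H^{2w+1}(\ol{D};\Z_2(w))$ with
\[
z|_E=yU_{\mathcal{N}},\qquad z|_{P'}=0,\qquad z|_{P\times0}=0.
\]

In $\CH_{n+c}(D)$ we have $[P\times0]=[E]+[P']$. We integrate $\phi(\ol{z})\gamma$ over both sides. By Proposition \ref{prop: trace} and the naturality of $\phi$, we get
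\[
\int_E\phi(\ol{y}\,U_{\mathcal{N}})\cdot g^*\gamma=0.
\]
Some twist of $\mathcal{N}$ by a very ample line bundle is globally generated. So $\mathcal{N}$ is pulled back along a map $g'\co X\rightarrow Y'$ to a product of Grassmannians. Moreover $U_{\mathcal{N}}\cap[E]$ is the class of the zero section $X \subset E$. By Lemma \ref{lem: thom} and Proposition \ref{prop: trace}, the last equation becomes
\[
\sum_\alpha\int_X\phi_\alpha(\ol{y})\cdot g'^*\gamma_\alpha\cdot g^*\gamma=0.
\]
The terms with $\alpha\neq0$ vanish by the induction hypothesis, applied to $Y\times Y'$. The remaining term is $\int_X\phi(\ol{y})\cdot g^*\gamma$.
\end{proof}

\subsection{Proof of the main theorem}

By Proposition \ref{prop: identity}, we may assume that $p=2$, and we must show that $\int_X\Sq^{2d}(\ol{y})=0$ for every torsion class $y\in H^{2d+1}(\ol{X};\Z_2(d))$. By Theorem \ref{thm: stable}, $\Sq^{2d}(\ol{y})=\Phi(\ol{y})$ for a stable operation $\Phi$ of weight $d$. Now apply Theorem \ref{thm: wu} with $n=2d$, $Y=\Spec\Z$ and $\gamma=1$. This proves Theorem \ref{thm: main}. \qed

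\subsection{The order of the higher Brauer group}

We prove Corollary \ref{cor: square}. We may assume that $X$ is connected. Let $\Lambda=\Z/p^r$, and let $\widehat{\RG}_c(X;\Lambda(d))$ be the fiber of
\[
\RG_{\syn}(X;\Lambda(d))\rightarrow\RG(X(\R);\Lambda(d)^{tG}).
\]
This is compactly supported cohomology with the usual Tate modification, because $G$ acts freely on $X(\mathbf{C})\setminus X(\R)$. Under our hypotheses, the syntomic complexes are Sato's $p$-adic \'etale Tate twists \cite[Theorem 1.8]{BM}. Sato's duality theorem \cite[\S 10]{Sat} says that
\[
\widehat{H}^i_c(X;\Lambda(d))\times H_{\syn}^{4d+1-i}(X;\Lambda(d))\rightarrow\widehat{H}_c^{4d+1}(X;\Lambda(2d))\cong\Lambda
\]
is a perfect pairing of finite groups. By Remark \ref{rem: trace}, we may use our trace for the last isomorphism.

We pass to $\ol{X}$ as in \cite[Appendix A]{FM}. There is nothing to do for odd $p$. For $p=2$, the product pairs the triangle \eqref{eq: real} with the triangle
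\[
\widehat{\RG}_c(X;\Lambda(d))\rightarrow\RG(\ol{X};\Lambda(d))\rightarrow\RG(X(\R);\tau^{\leq d}\Lambda(d)^{tG}).
\]
The manifold $X(\R)$ is closed of dimension $2d-1$. On each of its components, the trace is non-zero on the top class with coefficients in $\widehat{H}^{2d+1}(G;\Lambda(2d))$, since this class is the Gysin image of the generator of $\Br(\R)$ at a real point. Tate duality pairs $\widehat{H}^i(G;\Lambda(d))$ perfectly with $\widehat{H}^{2d+1-i}(G;\Lambda(d))$, and it exchanges the ranges $i\leq d$ and $i>d$. So the two real terms are dual, by Poincar\'e duality modulo $2$ on $X(\R)$.

By the five lemma, $H^i(\ol{X};\Lambda(d))$ and $H^{4d+1-i}(\ol{X};\Lambda(d))$ are finite groups in perfect duality. In the limit over $r$, the complex $\RG(\ol{X};\Z_p(d))$ is perfect and self-dual over $\Z_p$. Hence the torsion subgroup of its $H^{2d+1}$ is finite, and $\langle\cdot,\cdot\rangle_{\AT}$ is non-degenerate on it. The pairing is alternating by Theorem \ref{thm: main}, so the order of the group is a square. \qed

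\end{document}
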